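\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\term}[1]{{\bf #1}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\Gamma}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Spaces with Noetherian cohomology]{Spaces with Noetherian Cohomology Are Finitely Built from Classifying Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $p$-profinite space has finitely generated mod $p$ cohomology ring if and only if it is a retract of a finite complex of classifying spaces of its $p$-toral subgroups. It follows that the cochain algebra of every space with finitely generated mod $p$ cohomology is stratified.
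\end{abstract}

\maketitle

\section*{Introduction}

The Sullivan conjecture says that a finite complex receives no essential maps from $B\ZZ/p$. Miller proved it in \cite{Mi}, and Strom \cite{St} proved it again by resolving finite complexes into spheres. In Lannes's stronger form \cite{La}, it describes the maps from $B\ZZ/p$ to any space glued together from finitely many classifying spaces.

The basic example of such a space is the Borel construction on a finite $G$-complex, with $G$ a compact Lie group. Its mod $p$ cohomology ring is finitely generated, and Quillen \cite{Q1} used the gluing to describe that ring. Much of his description turned out to follow from finite generation alone \cite{Re,HLS,He}. This raises the question whether the geometry follows too: must a space with finitely generated cohomology be glued together from finitely many classifying spaces? Structure theorems of this kind are known for the classifying spaces of compact Lie groups and their homotopical analogues \cite{JMO,BLO2}, for those of Kac--Moody groups \cite{BK}, and for H-spaces \cite{BC}. All of them use the additional structure. We show that, up to retracts, the answer is always yes.

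We work with $p$-profinite spaces and write $H^*$ and $C^*$ for mod $p$ cohomology and cochains. Every ordinary space has a $p$-profinite completion with the same cochains. A \term{toral space} $BP$ is the classifying space of a $p$-compact toral group, that is, the total space of a fibration
\[
K(\ZZ_p^s,2)\longrightarrow BP\longrightarrow B\pi
\]
with $s\geq 0$ and $\pi$ a finite $p$-group. A \term{finite toral complex} is built from the empty space by attaching finitely many cells $BP\times D^n$ along $BP\times S^{n-1}$. A map is \term{faithful} if it carries essential maps out of $B\ZZ/p$ to essential maps. A faithful map $BP\to X$ plays the part of a subgroup of $X$.

\begin{thm}\label{thm:main}
For a $p$-profinite space $X$, every statement in this list follows from the one before it.
\begin{enumerate}
\item $H^*X$ is a finitely generated $\FF_p$-algebra.
\item $X$ is a retract of a finite toral complex, by a retraction that is faithful on every cell.
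\item There are finitely many faithful maps $BP_i\to X$ from toral spaces such that every map from a toral space to $X$ factors through one of them, and $C^*X$ lies in the thick subcategory of $C^*X$-modules generated by the $C^*BP_i$.
\item $C^*X$ lies in the thick subcategory generated by the modules $C^*BV$, for faithful maps $BV\to X$ with $V$ elementary abelian.
\item $H^*X$ is finitely generated, and it stratifies the category of $C^*X$-modules.
\end{enumerate}
If these statements hold and there is no faithful map $K(\ZZ_p,2)\to X$, then the groups $P_i$ are finite, and there is a map $X\to BU(N)$ whose fibers have finite cohomology.
\end{thm}

Statement (5) contains (1), so all five are equivalent. Stratification is meant in the sense of \cite{BIK}: localizing subcategories correspond bijectively to sets of homogeneous primes of $H^*X$, a set of primes going to the subcategory generated by their localized Koszul objects. Statement (3) is a Sylow theorem for $X$. The final assertion says that a space without circles is a Borel construction for $U(N)$.

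The retract cannot be omitted. Suppose $B\Sigma_3$ were itself such a complex at $p=3$. Its space of essential maps from $B\ZZ/3$, divided by the action of $B\ZZ/3$, would then be a finite complex with an even number of cells, but that space is contractible. The hypothesis on circles cannot be omitted either. The space $S^3\langle 3\rangle$ is a toral complex with two cells, and Castellana observed that it has no map to any $BU(N)$ with finite fiber \cite{BGS}.

\begin{cor}
If $X$ is any topological space with finitely generated mod $p$ cohomology ring, then that ring stratifies the category of $C^*(X;\FF_p)$-modules.
\end{cor}

Barthel, Castellana, Heard and Valenzuela \cite{BCHV} proved this for H-spaces and for the classifying spaces of a large class of groups. They reduced the general problem to an analogue of Chouinard's theorem, which statement (4) supplies.

Most of the work is in showing that (1) implies (2), where the Sullivan conjecture is the main tool. We alternately pass to centralizers and divide by central subgroups. This process need not stop. The central point of the paper is that when it does not, the relative cohomology stabilizes and the central subgroups fit together into a torus. Several ingredients are borrowed. The centralizer step is a variant of the decompositions of \cite{JM,DW2,He}, made finite by a theorem of Oliver \cite{Ol}. The use of coactions comes from Broto and Henn \cite{BH}, and the stabilization argument is modeled on Floyd's proof that a torus action has finitely many orbit types \cite{Fl}.

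\section{Preliminaries}

This section collects what we need about profinite spaces, Noetherian unstable algebras, cell attachments and central quotients. The letters $U$, $V$ and $L$ denote elementary abelian $p$-groups, $C$ a group of order $p$, and $\G$ a finite $p$-group.

\subsection{Profinite Spaces}

A $p$-finite space has finitely many components and finitely many nonzero homotopy groups, all of them finite $p$-groups. From now on, a \term{space} is a pro-object in the $\infty$-category of $p$-finite spaces. Ordinary spaces are tacitly completed. We use the following standard facts \cite{Mo,Lu1}, \cite[App.~E]{Lu2}.

The functor $C^*$ detects equivalences. It sends colimits to limits, cofiltered limits to colimits, and pullbacks to relative tensor products. In particular, base change preserves finite colimits. A map with contractible fibers is an equivalence, and every map has a Serre spectral sequence in continuous cohomology.

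For $G=\G$, $BV$ or $BV\rtimes\G$, the Borel construction identifies $G$-spaces with spaces over $BG$. A fibration over a connected space with fiber $BA$, where $A$ is a finite abelian $p$-group, is principal if its monodromy on $A$ is trivial. It is then classified by an element of $H^2(-;A)$.

A \term{pair} $(X,X')$ is an arbitrary map $X'\to X$. A map of pairs is a pushout square exactly when it induces an isomorphism on relative cohomology.

\medskip
\paragraph{\bf The Sullivan Conjecture}
By Lannes and Morel \cite{La,Mo}, for every space $X$ there is a natural isomorphism
\[
H^*(X^{BV})\cong T_VH^*X .
\]
The components of the mapping space $X^{BV}$ correspond to the maps of unstable algebras $H^*X\to H^*BV$. Since $T_V$ is exact, the same formula holds for pairs, and $X\mapsto X^{BV}$ preserves finite colimits. The homotopy fixed point space $X^{hC}$ is a fiber of $(X_{hC})^{BC}\to BC^{BC}$. By induction on $|\G|$, the functors $X\mapsto X^{h\G}$ and $X\mapsto X^{B\G}$ therefore preserve finite colimits. This is the form of the Sullivan conjecture that we use.

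\medskip
\paragraph{\bf Toral Spaces}
The cohomology of a toral space $BP$ is finitely generated. Moreover $BP=\colim BQ_n$, where $Q_n$ is an extension of $\pi$ by $(\ZZ/p^n)^s$, for large $n$. The map $BQ_n\to BP$ is faithful with fiber $K(\ZZ_p^s,1)$, and $BQ_n\to BQ_{n+1}$ induces multiplication by $p$ on these fibers. See \cite{DW3}.

\subsection{Noetherian Pairs}

We write $\Spec$ for the set of homogeneous primes.

\begin{lem}\label{lem:T}
Let $K$ be an unstable algebra that is finitely generated as an algebra. Let $M$ be an unstable $K$-module that is finitely generated over $K$.
\begin{enumerate}[(a)]
\item There are finitely many maps of unstable algebras $f:K\to H^*BV$, and $T_VM=\bigoplus_f T_V(M;f)$ is finitely generated over $K$.
\item The elements $v\in V$ for which $f$ restricts trivially to $\langle v\rangle$ form a subgroup $\ker f$. It is zero if and only if $H^*BV$ is finite over $K$. If $U\leq\ker f$, then $f$ is inflated from a map $\bar f:K\to H^*B(V/U)$, and inflation gives $T_V(M;f)\cong T_{V/U}(M;\bar f)$.
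\item $\Spec K$ is the colimit of the sets $\Spec H^*BV$ over the pairs $(V,f)$ with $\ker f=0$.
\item $T_V(M;f)\neq0$ if and only if $f$ vanishes on $\Ann M$.
\end{enumerate}
\end{lem}

\begin{proof}
These are known; see \cite{Re,HLS,DW2,He}. We recall the reason for (d). The ideal $\Ann M$ is closed under Steenrod operations, so $M$ is a module over the unstable algebra $K/\Ann M$. This gives one direction. If $f$ kills $\Ann M$, then the $H^*BV$-module $H^*BV\otimes_KM$ has full support. The localization theorem \cite{DW1} gives $T_V(H^*BV\otimes_KM;\mathrm{id})\neq0$, and this module is a base change of $T_V(M;f)$.
\end{proof}

Call $X$ \term{Noetherian} if $H^*X$ is a finitely generated algebra. A pair $(X,X')$ is \term{Noetherian} if $X$ is Noetherian and $H^*(X,X')$ is a finitely generated $H^*X$-module. A map $Y\to X$ from a Noetherian space is faithful if and only if $H^*Y$ is finite over $H^*X$. To see this, apply (c) to $H^*Y/(H^{>0}X)$.

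The \term{support} of any pair $(X,X')$ consists of the maps $f:BV\to X$ whose space of lifts to $X'$ is not contractible. The \term{rank} of the pair is the supremum of the ranks of the groups $V$ for faithful $f$ in the support.

\begin{lem}\label{lem:supp}
Let $(X,X')$ be a pair.
\begin{enumerate}[(a)]
\item Its support is closed under precomposition with homomorphisms. The support of $(Y,Y\times_XX')$ is the preimage of the support of $(X,X')$.
\item Suppose $(X,X')$ is Noetherian. Let $Y$ be a union of components of $X^{BV}$, with preimage $Y'$ in $X'^{BV}$. Then $(Y,Y')$ is Noetherian. The evaluation map $Y\to X$ is faithful and carries support into support.
\item Suppose $(X,X')$ is Noetherian. Its rank is the Krull dimension of $H^*(X,X')$. This module is finite over a subalgebra $S$ of $H^*X$ if $H^*BV$ is finite over $S$ for each faithful $BV\to X$ in the support.
\end{enumerate}
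\end{lem}

\begin{proof}
The lifts of a map on $B(U\times V)$ are the homotopy $V$-fixed points of the lifts of its restriction to $BU$. The lifts of a map are a retract of the lifts of any inflation of it. These two remarks prove the first claim in (a), and the second is clear. Part (b) follows from (a) and Lemma \ref{lem:T}(a). For (c), note that $f$ is in the support exactly when $T_V(H^*(X,X');f)\neq0$, and use Lemma \ref{lem:T}(c,d).
\end{proof}

\subsection{Dominated Pairs}

A map $Y'\to Y$ of spaces over $X$ is \term{dominated over $X$} if $Y$ is a retract, under $Y'$, of a space $E$ with the following two properties. It is obtained from $Y'$ by attaching finitely many toral cells, and each composite $BP\to E\to Y\to X$ is faithful. A pair $(X,X')$ is \term{dominated} if $X'\to X$ is dominated over $X$.

Fix $m\geq1$, and let $\V$ be the category of the groups $\FF_p^j$, $1\leq j\leq m$, and their injective homomorphisms.

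\begin{lem}\label{lem:dom}\
\begin{enumerate}[(a)]
\item The maps dominated over $X$ are closed under composition, cobase change and retracts, all formed over $X$.
\item Suppose the fibers of $\hat X\to X$ are toral and map faithfully to $\hat X$. Then the pullback of a dominated pair $(X,X')$ to $\hat X$ is dominated.
\item If a map $Y'\to Y$ of $\V^{op}$-diagrams over $X$ is objectwise dominated over $X$, then so is its colimit.
\item Colimits over $\V^{op}$ commute with $(-)^{BC}$. They also preserve the property of having cohomology finitely generated over $H^*X$, for $X$ Noetherian.
\end{enumerate}
\end{lem}

\begin{proof}
Cobase change is clear. If $E_1$ dominates $Y''\to Y'$ and $E_2$ dominates $Y'\to Y$, then $E_1\cup_{Y'}E_2$ dominates the composite. If $Z'\to Z$ is a retract of $Y'\to Y$, then $Z$ is a retract of $Z'\cup_{Y'}Y$ under $Z'$. This proves (a).

For (b), pull back the cells. A fibration with toral base and fiber has toral total space, by the homotopy exact sequence. Consider a map from $BC$ to a new cell that becomes null in $\hat X$. It is null in the old cell, so it factors through a fiber, and hence it is null.

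For (c) and (d) we use Oliver's observation \cite{Ol} that $\lim^i_\V F=0$ for $i\geq m$ and every functor $F$ from $\V$ to $\ZZ_{(p)}$-modules. Indeed, suppose $F$ is concentrated on one object $V$, of rank $j$. The Solomon--Tits theorem gives $\lim^iF=\Ext^{i-j+1}_{GL(V)}(\mathrm{St}_V,F(V))$, and the Steinberg module is projective at $p$.

The nerves of the categories $\V/V$ form a free CW diagram of contractible spaces, with finitely many cells in each dimension. Let $E$ be its completed $(m+1)$-skeleton. The values of $E$ are $m$-connected. The obstructions to finding a point of $\lim_\V E$ lie in the groups $\lim^{i+1}\pi_iE$, so they vanish. Thus the one-point diagram is a retract of $E$, and $\colim Y$ is a natural retract of the coend $Y\times_\V E$.

This coend is a finite colimit, built from pieces $Y(V)\times D^n$. That proves (d). The map $Y'\times_\V E\to Y\times_\V E$ is a finite composite of cobase changes of maps
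\[
(Y'(V)\times D^n)\cup (Y(V)\times S^{n-1})\longrightarrow Y(V)\times D^n .
\]
Each of these is dominated, by the cells for $Y'(V)\to Y(V)$ multiplied by $D^n$. Now (a) gives (c).
\end{proof}

\subsection{Central Quotients}

Suppose the group $BV$ acts on a pair $(X,X')$, with Borel construction $(\bar X,\bar X')$. Put $\D=H_*BV$. The bar filtration gives the multiplicative Rothenberg--Steenrod spectral sequence
\begin{equation}\label{eq:RS}\tag{RS}
\Ext_\D(\FF_p,H^*(X,X'))\Longrightarrow H^*(\bar X,\bar X').
\end{equation}
For a point it collapses, by the Cartan--Serre computation of $H^*K(V,2)$. Hence $\Ext_\D(\FF_p,\FF_p)$ always acts by permanent cycles.

Let $x_1,\dots,x_s$ be the Bocksteins of a basis of $H^1BV$, let $q$ be a power of $p$, and put $S_q=\FF_p[x_1^q,\dots,x_s^q]$. As an algebra, $\D=\D_0\otimes\D_1$. Here $\D_1$ is spanned by the duals of the monomials in $S_q$, and $\D_0$ by the duals of the monomials divisible by no $x_i^q$. The algebra $\D_0$ is a finite tensor product of exterior and truncated polynomial algebras. For $q=1$ it is exterior on $s$ classes of degree one.

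\begin{lem}\label{lem:hopf}
Let $N$ be a finitely generated graded $S_q$-module with a compatible coaction of $H^*BV$, and let $Q=N^{\D_1}$. Then $N\cong S_q\otimes Q$, and $\Ext_\D(\FF_p,N)\cong\Ext_{\D_0}(\FF_p,Q)$.
\end{lem}

\begin{proof}
The projection $H^*BV\to S_q$ that kills the other monomials is an $S_q$-linear coalgebra map. It makes $N$ a Hopf module over $S_q$. The fundamental theorem of Hopf modules gives $N\cong S_q\otimes Q$. So $N$ is cofree over $\D_1$, and the second claim follows by change of rings.
\end{proof}

\begin{lem}\label{lem:quot}
If $(X,X')$ is Noetherian and the orbit maps $BV\to X$ are faithful, then $(\bar X,\bar X')$ is Noetherian.
\end{lem}

\begin{proof}
We may assume $X$ is connected. Put $K=H^*X$, and let $I$ be the kernel of the restriction $K\to H^*BV$ to an orbit. Then $I$ is a subcomodule, and $K/I$ is a Hopf subalgebra over which $H^*BV$ is finite. For large $q$, the primitive elements $x_i^q$ vanish in the finite quotient Hopf algebra, so $S_q\subseteq K/I$. Fix such a $q$, and let $R$ be the finitely generated subalgebra $\Ext_{\D_0}(\FF_p,\FF_p)$ of $\Ext_\D(\FF_p,\FF_p)$.

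Let $J\subseteq K$ be the ideal generated by $H^{>0}\bar X$, and choose $y_1,\dots,y_t\in H^{>0}\bar X$ that generate it. A map $BU\to X$ that kills $J$ is null in $\bar X$. It therefore factors through an orbit and kills $I$. By Lemma \ref{lem:T}(c) for $K/J$, the ideal $I$ is nilpotent modulo $J$.

Let $N$ be a finitely generated $K$-module with compatible coaction, and write $e(N)=\Ext_\D(\FF_p,N)$. We claim that $e(N)$ is finitely generated over $R[y_1,\dots,y_t]$. If $JN=0$, filter $N$ by the powers of $I$ and apply Lemma \ref{lem:hopf} to the finitely many layers.

In general, induct on the number of $y_j$ that act nontrivially. Multiplication by such a $y_j$ is a comodule map, and the claim holds for its kernel and cokernel. The long exact sequences show that $e(N)/y_je(N)$ is finitely generated. The graded Nakayama lemma proves the claim.

Now apply the claim to $H^*X$ and to $H^*(X,X')$. The ring $R[y_1,\dots,y_t]$ is Noetherian and acts on \eqref{eq:RS} by permanent cycles. So $H^*\bar X$ and $H^*(\bar X,\bar X')$ are finite over a finitely generated subalgebra of $H^*\bar X$.
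\end{proof}

\section{(1) implies (2)}

The induction requires both pairs and finite group actions. Call a pair $(X,X')$ with an action of $\G$ \term{$\G$-dominated} if $(X_{h\G},X'_{h\G})$ is dominated. The words Noetherian, support and rank continue to refer to the underlying pair.

\begin{thm}\label{thm:rel}
Every Noetherian $\G$-pair is $\G$-dominated.
\end{thm}

Taking $\G=1$ and $X'=\emptyset$ gives (2). The proof of Theorem \ref{thm:rel} fills the rest of this section. We use without comment that covering maps are faithful, and that a faithful $\G$-map induces a faithful map of Borel constructions.

\subsection{Pairs with Finite Cohomology}

In the first case, $X$ itself may be arbitrary.

\begin{prop}\label{prop:finite}
If $(X,X')$ is a $\G$-pair and $H^*(X,X')$ is finite, then $X$ is obtained from $X'$ by attaching finitely many cells $\G/\Delta\times D^n$.
\end{prop}

\begin{proof}
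First let $\G=1$. The relative cohomology lives on finitely many components of $X$, so we may assume $X$ is connected. Let $n$ be least with $H^n(X,X')\neq0$, and let $F$ be the fiber of $X'\to X$. A pro-$p$ group has nonzero invariants in every nonzero discrete $\FF_p$-module. The Serre spectral sequence therefore shows that $\tilde H^iF=0$ for $i<n-1$, and that $H^n(X,X')$ embeds in $\tilde H^{n-1}F$. (When $n=0$, the fiber is empty.) By the Hurewicz theorem, some map $(D^n,S^{n-1})\to(X,X')$ is nonzero on $H^n$. Attaching this cell to $X'$ lowers $\dim H^*(X,X')$ by one, so finitely many cells suffice.

For general $\G$, the module $M=H^*(X_{h\G},X'_{h\G})$ is finitely generated over $H^*B\G$. Lemma \ref{lem:T} then yields the two basic facts of Smith theory.
\begin{itemize}
\item For each subgroup $\Delta$, the group $H^*(X^{h\Delta},X'^{h\Delta})$ is finite. It suffices to treat $\Delta=\G=C$. There $T_C(M;\mathrm{id})=H^*BC\otimes H^*(X^{hC},X'^{hC})$, and part (a) applies.
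\item If $X'^{hC}\to X^{hC}$ is an equivalence for every $C\leq\G$ of order $p$, then $M$ is finite. This follows from parts (c) and (d).
\end{itemize}

Call $\Delta$ bad if $X'^{h\Delta}\to X^{h\Delta}$ is not an equivalence. Choose a maximal bad subgroup $\Delta$, with normalizer $N$. By the two facts, the Borel construction of $N/\Delta$ on $(X^{h\Delta},X'^{h\Delta})$ has finite relative cohomology. By the first paragraph, $X^{h\Delta}$ is obtained from $X'^{h\Delta}$ by attaching finitely many free $N/\Delta$-cells. Set
\[
X''=X'\cup_{\G\times_NX'^{h\Delta}}(\G\times_NX^{h\Delta}).
\]
This space is obtained from $X'$ by attaching finitely many cells $\G/\Delta\times D^n$, and it maps to $X$.

By the Sullivan conjecture, homotopy fixed points can be computed cell by cell. Since $(\G/\Delta)^\Delta=N/\Delta$, we get $X''^{h\Delta}\simeq X^{h\Delta}$. Nothing changes for subgroups that are not subconjugate to $\Delta$. So fewer subgroups are contained in a bad subgroup for $(X,X'')$ than for $(X,X')$, and we finish by induction.
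\end{proof}

\subsection{Removing a Singular Set}

Let $(X,X')$ be a Noetherian $\G$-pair. Let $L$ be a finite $\FF_p\G$-module, and let $g\in H^2(X;L)$ be a $\G$-invariant class whose Bockstein $\beta g$ is zero. The kernel of $\beta$ on $H^2BV$ is $\beta H^1BV$. So for each $f:BV\to X$ there is a unique homomorphism
\[
\lambda_f:V\to L\qquad\text{with}\qquad f^*g=\beta\lambda_f .
\]
Always $\ker f\leq\ker\lambda_f$. We call $(X,X',g)$ \term{linear} of width $\dim L$ if $f^*g\neq0$ for every essential $f:BC\to X$ in the support. Equivalently, $\ker f=\ker\lambda_f$ for every $f$ in the support.

Let $Y(V)\subseteq X^{BV}$ consist of the faithful maps $f$ with $\lambda_f=0$, and let $Y'(V)\subseteq X'^{BV}$ be its preimage.

\begin{prop}\label{prop:sing}
There is a $\G$-equivariant factorization $X'\to X''\to X$ for which $(X,X'',g)$ is Noetherian and linear. If $(X,X'')$ and all the pairs $(Y(V),Y'(V))$ with $V\neq0$ are $\G$-dominated, then so is $(X,X')$.
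\end{prop}

\begin{proof}
In the definition of $\V$, take $m$ at least the Krull dimension of $H^*X$. Put
\[
X''=X'\cup_{\colim Y'}\colim Y .
\]
By Lemma \ref{lem:dom}, the pair $(X,X'')$ is Noetherian and the second assertion holds.

Let $e:BC\to X$ be essential with $e^*g=0$. To show that $e$ is outside the support of $(X,X'')$, it suffices to show that
\[
\colim Y(V)^{BC}\to X^{BC}\qquad\text{and}\qquad\colim Y'(V)^{BC}\to X'^{BC}
\]
are equivalences over the component $X^{BC}_e$.

Let $\R$ be the category of pairs $(V,f)$, where $V\in\V$ and $f$ is a homotopy class of maps $B(V\times C)\to X$ that is faithful on $V$, equals $e$ on $C$, and has $\lambda_f=0$. Since $\lambda_f$ is a homomorphism, it vanishes as soon as it vanishes on $V$ and on $C$. The part of the first colimit lying over $e$ is therefore the colimit over $\R^{op}$ of $F(V,f)=X^{B(V\times C)}_f$.

Put $\bar V=(V\times C)/\ker f$, and let $\tilde f$ be the composite of the sum map $B(\bar V\times C)\to B\bar V$ with $\bar f$. Then $\Phi(V,f)=(\bar V,\tilde f)$ defines an endofunctor of $\R$. Let $c=(C,e\circ\mathrm{sum})$. The inclusions of $V$ and $C$ in $\bar V$ are natural transformations
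\[
\mathrm{id}\longrightarrow\Phi\longleftarrow c .
\]
By Lemma \ref{lem:T}(b), $F$ sends the first of these to an equivalence. The canonical map $\colim F\Phi\to\colim F$ is thus an equivalence, and by the second it factors through $F(c)$. So $F(c)\to\colim F$ has a section. The composite $F(c)\to\colim F\to X^{BC}_e$ is an equivalence, again by Lemma \ref{lem:T}(b). Hence both maps in it are equivalences.

For $X'$, replace each $F(V,f)$ by its preimage and apply Lemma \ref{lem:T}(b) to the module $H^*X'$.
\end{proof}

\subsection{Assembling a Torus}

\begin{lem}\label{lem:tower}
Let $N_0\to N_1\to\cdots$ be principal $B(\ZZ/p)^s$-bundles such that the fibers of each composite $N_n\to N_{n+2}$ are $B(\ZZ/p^2)^s$. Put $W=\colim N_n$. Then each fiber of $N_0\to W$ is the colimit of fibers of the maps $N_0\to N_n$, and it is a $K(\ZZ_p^s,2)$.
\end{lem}

\begin{proof}
The fibers of $N_0\to N_n$ through a chosen point of $N_0$ are spaces $BA_n$, for finite $p$-groups $1=A_0<A_1<\cdots$. These are normal in their union $A$, and $A_{n+2}/A_n\cong(\ZZ/p^2)^s$. So the $p$th power map $A_{n+2}/A_{n+1}\to A_{n+1}/A_n$ is bijective. It follows that $A$ has no quotient of order $p$, and hence no nontrivial finite quotient. Thus $A$ centralizes each $A_n$. We conclude that $A\cong(\ZZ/p^\infty)^s$ and $A_n=A[p^n]$.

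For $n<m$, the fiber of $N_n\to N_m$ is $B(A_m/A_n)$. The map $A_m/A_n\to A_{m+1}/A_{n+1}$ is isomorphic to multiplication by $p$ on $(\ZZ/p^{m-n})^s$, which is zero on reduced cohomology. So $(N_m,N_n)\to(N_{m+1},N_{n+1})$ induces zero on the relative Serre spectral sequences, and it raises the filtration of their abutments. Fix a degree $j$ and put $c=j+1$. Then
\[
H^i(N_{m+c},N_{n+c})\longrightarrow H^i(N_m,N_n)
\]
is zero for $i\leq j+1$.

Put $G_n=H^jN_n$. The exact sequences of these pairs give two conclusions. First, the image of $G_m\to G_n$ is independent of $m\geq n+c$. Second, an element of $G_{m+c}$ that dies in $G_c$ already dies in $G_m$. Therefore the $\lim^1$ terms vanish, and
\begin{equation}\label{eq:W}\tag{$*$}
H^jW\cong\im\bigl(H^jN_{2c}\to H^jN_c\bigr).
\end{equation}

Next we show that $\colim(Y\times_WN_n)\to Y$ is an equivalence for every $Y\to W$. Suppose first that $Y\to W$ is pulled back from a map of $p$-finite spaces. On spaces over $W$, the functor $C^*(Y\times_W-)$ is then cohomology with coefficients in a complex of local systems, whose cohomology sheaves are finite, unipotent and in nonnegative degrees. Such a functor sends colimits to limits, because $C^*$ does. This settles the first case. A general $Y$ is a cofiltered limit of such spaces over $W$. Formula \eqref{eq:W} applies to every pulled-back sequence and commutes with filtered colimits, so the general case follows.

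Take $Y$ to be a point. The fibers $F_n$ of $N_n\to W$ have contractible colimit, and there are fiber sequences $BA_n\to F_0\to F_n$. Since $A$ has no finite quotients, the maps $A_n\to\pi_1F_0$ are trivial. So $\pi_0F_n$ and $\pi_1F_n$ are independent of $n$, and each $F_n$ is simply connected. The towers $\tilde H^jF_n$ have stable images and limit zero, so they are pro-zero. The Serre spectral sequences now give $H^*F_0\cong\lim H^*BA_n$. Thus $F_0$ is the completion of $BA$, which is $K(\ZZ_p^s,2)$.
\end{proof}

\subsection{Linear Pairs}

\begin{prop}\label{prop:linear}
If Theorem \ref{thm:rel} holds for pairs of rank less than $s$, then every linear Noetherian $\G$-pair of width $s$ is $\G$-dominated.
\end{prop}

\begin{proof}
Let $(X,X',g)$ be such a pair, and put $M=H^*(X,X')$. Let $S$ be the polynomial algebra on $L^*$, placed in degree two and acting through $g$. By linearity, $\lambda_f$ is injective for each faithful $f$ in the support. So the pair has rank at most $s$, and $M$ is finite over $S$ by Lemma \ref{lem:supp}(c). The case $s=0$ is thus Proposition \ref{prop:finite}, and we assume $s>0$.

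Let $Z\subseteq X^{BL}$ consist of the maps $f$ with $\lambda_f=\mathrm{id}$, and let $Z'$ be its preimage in $X'^{BL}$. Put $M_Z=H^*(Z,Z')$. This is a summand of $T_LM$, so it is finite over $H^*X/\Ann M$, and hence over $S$.

\medskip
\noindent\emph{Step 1: the Noetherian pair $(X,X'\cup_{Z'}Z)$ has rank less than $s$.}

Let $f:BU\to X$ be faithful, with $U$ of rank at least $s$. We must show that
\[
T_U(M;f)\longrightarrow T_U(M_Z;f)=\bigoplus_hT_{L\times U}(M;h)
\]
is an isomorphism. Here $h$ runs over the extensions of $f$ to $B(L\times U)$ with $\lambda_h|_L=\mathrm{id}$.

If $f$ is outside the support of $(X,X')$, then so is every $h$, and both sides vanish. Otherwise $\lambda_f$ is an isomorphism. For $h$ in the support, $\ker h=\ker\lambda_h$ is a complement to $U$ that depends only on $f$. So exactly one $h$ contributes, namely the inflation of $f$ along the projection with this kernel. Lemma \ref{lem:T}(b) gives the isomorphism.

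\medskip
\noindent\emph{Step 2: the quotient of $(Z,Z')$ by $BL$ is again linear of width $s$.}

The group $BL\rtimes\G$ acts on $(Z,Z')$. Let $(X_1,X_1')$ be the Borel construction for $BL$. It is a $\G$-pair, and the bundle $Z\to X_1$ has an invariant class $g_1\in H^2(X_1;L)$. Pull $g$ back to $Z$. It restricts on each orbit to $\beta\iota$, where $\iota\in H^1(BL;L)$ is the identity. The orbits are therefore faithful, and $(X_1,X_1')$ is Noetherian by Lemma \ref{lem:quot}.

Under the action $BL\times Z\to Z$ we have
\begin{equation}\label{eq:coact}\tag{$**$}
g\longmapsto\beta\iota\otimes1+1\otimes g .
\end{equation}
Indeed, a nonzero term in $H^1BL\otimes H^1Z$ would contribute a nonzero term in $H^2BL\otimes H^1Z$ to the image of $\beta g=0$.

Let $\hat Z\to Z$ be the bundle classified by $g$. The fibers of $\hat Z\to X_1$ are $B(\ZZ/p^2)^s$. Over a loop in $X_1$, the space $Z$ pulls back to $BL\times S^1$. By \eqref{eq:coact}, $\hat Z$ pulls back to $B(\ZZ/p^2)^s\times S^1$. So the monodromy is trivial, and $\hat Z\to X_1$ is classified by a lift of $g_1$ to $H^2(X_1;(\ZZ/p^2)^s)$. Hence $\beta g_1=0$.

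Suppose an essential map $BC\to X_1$ in the support killed $g_1$. Pulling back the bundle would give a faithful map $B(L\times C)\to Z$ in the support of $(Z,Z')$. By Lemma \ref{lem:supp}(b), the pair $(X,X')$ would have rank greater than $s$. This contradiction proves linearity.

\medskip
\noindent\emph{Step 3: stabilization.}

Iterating Step 2 gives a diagram of $\G$-pairs, of which we display only the first entries:
\[
X=X_0\longleftarrow Z_0\longrightarrow X_1\longleftarrow Z_1\longrightarrow X_2\longleftarrow\cdots .
\]
Write $M_n=H^*(X_n,X_n')$. We claim that $M_n\to H^*(Z_n,Z_n')$ is an isomorphism for all large $n$.

By \eqref{eq:coact} and Lemma \ref{lem:hopf} with $q=1$, we have $H^*(Z_n,Z'_n)\cong S\otimes Q_n$ for a finite graded vector space $Q_n$. By Step 1, the kernel and cokernel of $M_n\to S\otimes Q_n$ have Krull dimension less than $s$. Hence
\[
\operatorname{rank}_SM_n=\dim Q_n .
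\]

The spectral sequence \eqref{eq:RS} for $Z_n\to X_{n+1}$ has $E_2$-term $\Ext_{\D_0}(\FF_p,Q_n)$, where $\D_0$ is exterior. It is a spectral sequence of modules over $\Ext_{\D_0}(\FF_p,\FF_p)=S$, and this action detects the action of $g_{n+1}$ on $M_{n+1}$. The Koszul resolution shows that the $E_2$-term is the homology of an $S$-linear differential on $S\otimes Q_n$. Therefore
\[
\dim Q_{n+1}=\operatorname{rank}_SM_{n+1}\leq\dim Q_n .
\]
A nonzero differential on a free $S$-module lowers the rank. So if equality holds, all the differentials vanish, and $M_{n+1}\cong S\otimes Q_n$ as graded modules.

Equality does hold for all large $n$; call the common dimension $\rho$. Then $M_{n+1}\to H^*(Z_{n+1},Z'_{n+1})$ is an injection $S\otimes Q_n\to S\otimes Q_{n+1}$ of free modules of rank $\rho$. Let $d_n\geq0$ be the sum of the degrees of a basis of $Q_n$. The determinant of this injection is a nonzero element of $S$ of degree $d_n-d_{n+1}$. So the sequence $d_n$ is eventually nonincreasing, hence eventually constant, and from then on the determinant is a unit. This proves the claim.

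\medskip
\noindent\emph{Step 4: passage to the limit.}

If $(X_{n+1},X'_{n+1})$ is $\G$-dominated, then so is $(Z_n,Z'_n)$, by Lemma \ref{lem:dom}(b). By Step 1, the hypothesis and Lemma \ref{lem:dom}(a), so is $(X_n,X'_n)$. We may therefore discard finitely many terms. By Step 3 we may then assume that every $(Z_n,Z'_n)\to(X_n,X'_n)$ is a pushout square, and that every $M_n$ is free of rank $\rho$. Put
\[
N_n=Z_n\times_{X_{n+1}}Z_{n+1}\times_{X_{n+2}}Z_{n+2}\times\cdots ,
\]
and define $N_n'$ in the same way from the primed spaces.

Since $Z'_n=Z_n\times_{X_{n+1}}X'_{n+1}$ and base change preserves pushouts, each finite stage of this limit has relative cohomology $M_n$. Hence $(N_n,N'_n)\to(X_n,X'_n)$ is a pushout square.

The map $N_n\to N_{n+1}$ is the principal bundle classified by $g_{n+1}$, and $N'_n$ is its pullback to $N'_{n+1}$. The class $g_{n+1}$ restricts to $\beta\iota$ on the fibers of $N_{n+1}\to N_{n+2}$. So Lemma \ref{lem:tower} applies to both sequences. Let $W$ and $W'$ be their colimits. Then $N_0\to W$ has fibers $K(\ZZ_p^s,2)$, and a comparison of fibers gives $N'_0\simeq N_0\times_WW'$.

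Each $M_n$ is finite in every degree, so $H^*(W,W')=\lim M_n$. The map $M_{n+1}\to M_n$ kills the multiples of $g_{n+1}$, so its image has dimension at most $\rho$. Thus $H^*(W,W')$ is finite. By Proposition \ref{prop:finite}, $W_{h\G}$ is obtained from $W'_{h\G}$ by attaching finitely many cells $B\Delta\times D^j$ with $\Delta\leq\G$.

Pull these cells back to $(N_0)_{h\G}$, and push the result out to $X_{h\G}$. This builds $X_{h\G}$ from $X'_{h\G}$ with finitely many cells $BP\times D^j$, where $BP$ fibers over $B\Delta$ with fiber $K(\ZZ_p^s,2)$. It remains to see that they are faithful. An essential map $BC\to BP$ is either essential in $B\G$, or factors essentially through $BL\to K(\ZZ_p^s,2)$. In the second case it is detected by $g$.
\end{proof}

\subsection{The Induction}

\begin{proof}[Proof of Theorem \ref{thm:rel}]
We induct on the rank $r$, for all $\G$ at once. Proposition \ref{prop:finite} covers $r\leq0$. Let $r>0$, and assume the theorem for smaller ranks. By Proposition \ref{prop:linear}, linear pairs of width at most $r$ are $\G$-dominated. We prove the following statement, whose case $A=0$ completes the induction.

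\begin{quote}
Let $(X,X')$ be a Noetherian $\G$-pair, and let $A$ be a finite abelian group with $p^2A=0$. Let $\hat X\to X$ be a $\G$-map whose underlying map is a principal $BA$-bundle with faithful fibers. If the pulled-back pair $(\hat X,\hat X')$ has rank at most $r$, then $(X,X')$ is $\G$-dominated.
\end{quote}

Passing to components and their stabilizers, we may assume $X$ is connected. We may also assume $X'\to X$ is not an equivalence. Then the null maps lie in the support of $(X,X')$, so the faithful map $BA[p]\to\hat X$ lies in the support of $(\hat X,\hat X')$. Thus $A$ has rank at most $r$, and $|A|\leq p^{2r}$. This allows us to argue by downward induction on $|A|$.

The monodromy of $\hat X_{h\G}\to X_{h\G}$ makes $A$ a $\G$-module, and the class of the bundle in $H^2(X;A)$ is invariant. Let $g$ be its image in $H^2(X;L)$, where $L=A/A[p]$. The map $A\to L$ factors through a free $\ZZ/p^2$-module, so $\beta g=0$. Apply Proposition \ref{prop:sing}. The resulting linear pair has width $\dim L\leq r$, so it is $\G$-dominated. It remains to treat $(Y,Y')=(Y(V),Y'(V))$ for $V\neq0$.

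Choose $C\leq V$ of order $p$. The group $BC\times\G$ acts on $(Y,Y')$, and the $BC$-orbits are faithful. By Lemma \ref{lem:quot}, the quotient $(\bar Y,\bar Y')$ by $BC$ is a Noetherian $\G$-pair. By Lemma \ref{lem:dom}(b), it suffices to show that this quotient is $\G$-dominated.

Put $\hat Y=Y\times_X\hat X$, and work over one component of $\bar Y_{h\G}$. The fiber of $\hat Y\to\bar Y$ is $BA'$, where $A'$ is a central extension of $C$ by $A$. Since $C$ is cyclic, $A'$ is abelian. Since $g$ vanishes on $BC$, a generator of $C$ has a lift $a$ with $pa\in A[p]$. Hence $p^2A'=0$. The map $BA'\to\hat Y$ is faithful, because $BA\to\hat X$ and $BC\to Y$ are.

Let $\G'$ be the image of the fundamental group of our component in $\G\times\Aut(A')$. It is a finite $p$-group. The corresponding covering pair $(\bar Y_1,\bar Y_1')$ is a $\G'$-pair whose Borel construction is the pair we wish to dominate. It is a finite $p$-covering of a component of $(\bar Y,\bar Y')$. It is therefore Noetherian, since its cohomology is cohomology of that component with finite unipotent coefficients. The pullback $\hat Y_1\to\bar Y_1$ of $\hat Y$ is a principal $BA'$-bundle with faithful fibers.

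By Lemma \ref{lem:supp}(a,b), the composite $\hat Y_1\to\hat Y\to\hat X$ carries support into support. It is also faithful. Indeed, a map $BC\to\hat Y$ that is null in $\hat X$ is null in $Y$, so it factors through $BA$ and is null. The pulled-back pair on $\hat Y_1$ thus has rank at most $r$. Since $|A'|>|A|$, the downward induction shows that $(\bar Y_1,\bar Y'_1)$ is $\G'$-dominated.
\end{proof}

\section{(2) implies (3)}

Let $Y\to X$ be the retraction in (2), and let $BP_i\to X$ be its restrictions to the cells. The $C^*X$-module $C^*Y$ has a finite filtration whose layers are shifts of the $C^*BP_i$, and $C^*X$ is a retract of it.

Let $Q$ be a finite $p$-group. By the Sullivan conjecture, $Y^{BQ}$ is built from the pieces $BP_i^{BQ}\times D^n$. So every map $BQ\to Y$ factors through a cell, and hence every map $BQ\to X$ factors through some $BP_i$.

Finally, consider a map to $X$ from a toral space $BP=\colim BQ_n$. There is one index $i$ for which all of its restrictions $BQ_n\to X$ lift to $BP_i$. The spaces of lifts form a tower of nonempty profinite spaces. Its limit is nonempty, and a point of the limit is a lift of $BP\to X$.

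\section{(3) implies (4)}

It suffices to prove (4) for a toral space $BP$. We work with complexes of local systems on its underlying ordinary space.

Let $\mathcal F_n$ be the cofiber of the map from the constant system $\FF_p$ to the fiberwise cochains of $BQ_n\to BP$. Its cohomology is that of $K(\ZZ_p^s,1)$ in degrees $1,\dots,s$. The maps $\mathcal F_{n+1}\to\mathcal F_n$ are zero on cohomology, so the Postnikov filtration shows that $\mathcal F_{n+s}\to\mathcal F_n$ is null. The connecting map $\mathcal F_{n+s}\to\Sigma\FF_p$ factors through $\mathcal F_n$, so it is null as well. Thus $C^*BP$ is a retract of the module $C^*BQ_{n+s}$.

We are reduced to the case of a finite $p$-group $Q$. Carlson \cite{Ca} proved that $\FF_p$ is a summand of a finite $\FF_pQ$-module with a filtration whose quotients are induced from elementary abelian subgroups $V$. Each such quotient is in turn filtered by copies of $\FF_p[Q/V]$. Applying $C^*(BQ;-)$ gives (4).

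\section{(4) implies (5)}

Only finitely many maps $BV\to X$ are needed in (4). Choose a finitely generated subalgebra of $H^*X$ over which their cohomology rings are all finite. The modules whose cohomology is finite over this subalgebra form a thick subcategory. That subcategory contains $C^*X$, so $X$ is Noetherian.

The rest follows the descent argument of \cite{BCHV}. By \cite{BIK}, the category of $C^*BV$-modules is stratified, and extension of scalars along a subgroup inclusion takes the support of a module to its preimage. By Lemma \ref{lem:T}(c), each $C^*X$-module $M$ therefore determines a set $\sigma(M)\subseteq\Spec H^*X$ with the following property. For every faithful $BV\to X$, the preimage of $\sigma(M)$ is the support of $C^*BV\otimes_{C^*X}M$. The localized Koszul object of a prime $\mathfrak p$ has $\sigma=\{\mathfrak p\}$.

It remains to show that $N$ lies in the localizing subcategory generated by modules $M_\alpha$ if and only if $\sigma(N)\subseteq\bigcup\sigma(M_\alpha)$. Necessity is clear. Suppose the inclusion holds. By stratification for $V$, each $C^*BV\otimes_{C^*X}N$ is built from the modules $C^*BV\otimes_{C^*X}M_\alpha$, and hence from the $M_\alpha$. By (4), $N$ is built from the modules $C^*BV\otimes_{C^*X}N$.

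\section{Spaces Without Circles}

Assume now that $X$ is Noetherian and admits no faithful map from $K(\ZZ_p,2)$. Then every cell of the complex $Y$ in (2) has a finite group $P$. We extend multiples of the regular representation over $Y$ one cell at a time, an idea used for fusion systems in \cite{CL} and for orbispaces in \cite{Pa}.

Fix a prime $\ell\neq p$, and write $G_a=GL_a(\FF_\ell)$. The components of $BG_a^{BP}$ correspond to the isomorphism classes of representations $P\to G_a$, and each is the completed classifying space of the centralizer \cite{BLO1}. For $k$ copies of the regular representation, this centralizer is $GL_k(\FF_\ell P)$.

Suppose that a stage $Y_0$ in the construction of $Y$ has a map to $BG_a$ that is a multiple of the regular representation on each cell. Let $BP\times D^n$ be the next cell. We are free to compose with a block diagonal map $G_a\to G_{ja}$, so the case $n=0$ is clear.

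Let $n>0$. Each map $BP\times\{x\}\to Y_0$, with $x\in S^{n-1}$, is faithful and factors through an earlier cell. So it gives a multiple of the regular representation of $P$, say $k$ copies. This settles the case $n=1$. For $n>1$, the obstruction to extending over the cell is a map from $S^{n-1}$ to the completion of $BGL_k(\FF_\ell P)$.

The image of this obstruction in $K_{n-1}(\FF_\ell P)\otimes\ZZ_p$ has finite order, because $\FF_\ell P$ is a product of matrix algebras over finite fields \cite{Q2}. Composing with $G_a\to G_{ja}$ multiplies that image by $j$. By homological stability \cite{vdK}, the map $BGL_{jk}(\FF_\ell P)\to BGL(\FF_\ell P)$ is $n$-connected after completion once $j$ is large. So a large multiple $j$ of the order kills the obstruction.

We obtain a map $Y\to BG_a$ that is faithful on every cell. Every map $BC\to Y$ factors through a cell, so the map itself is faithful. The complex regular representation of $G_a$ now gives a faithful composite
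\[
X\longrightarrow Y\longrightarrow BG_a\longrightarrow BU(N).
\]
Thus $H^*X$ is finite over the polynomial ring $H^*BU(N)$. The Eilenberg--Moore spectral sequence shows that the fiber has finite cohomology, which completes the proof of Theorem \ref{thm:main}.

\end{document}
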